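\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\rk}{rk}

\title{The Erd\H{o}s--Hajnal problem on locally Ramsey graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Erd\H{o}s and Hajnal asked for the least $m$ such that, in some graph on $n$ vertices, every set of $m$ vertices contains both a clique and an independent set of size $\log n$. In particular, they asked whether $m=(\log n)^3$ is possible. The best known bounds were $m=\Omega((\log n)^3/\log\log n)$, due to Alon and Sudakov, and $m\le 2^{2^{(\log\log n)^{1/2+o(1)}}}$, due to Alon, Buci\'c and Sudakov. We improve both and prove that
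\[
m=2^{(\log\log n)^{2-o(1)}}.
\]
Thus the answer is negative, even if $(\log n)^3$ is replaced by any fixed power of $\log n$.
\end{abstract}

\section{Introduction}

Let $m_n(k)$ be the least $m$ for which there is an $n$-vertex graph in which every set of $m$ vertices contains both a clique and an independent set of size at least $k$. Such graphs are called \emph{locally Ramsey}. Determining $m_n(2)$ is the diagonal Ramsey problem. Throughout, $\log$ is the binary logarithm and $\ln$ is the natural logarithm.

For small $k$, random graphs are optimal up to a constant factor. Alon, Buci\'c and Sudakov \cite{ABS} proved that $m_n(k)=\Theta(k\log n)$ when $n$ is large in terms of $k$. Tran \cite{Tran} showed that, for $m\ge 2k-2$, the generalized Ramsey number $f_{2k-2}(m,k,k)$ of Erd\H{o}s and O'Neil \cite{EO} is the least $n$ with $m_n(k)>m$. He also proved that its logarithm is $\Theta(m/k)$ for $2\le k\le \log m/(120\log\log m)$.

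For larger $k$ the random graph $G(n,1/2)$ is a poor choice, since it requires $m$ to be exponential in $k$. Erd\H{o}s and Hajnal (see \cite{Erdos,ABS}) asked about the case $k=\log n$, and specifically whether $m_n(\log n)\le(\log n)^3$. To our knowledge, the best previous bounds are
\[
\Omega\left(\frac{(\log n)^3}{\log\log n}\right)\le m_n(\log n)\le 2^{2^{(\log\log n)^{1/2+o(1)}}}.
\]
The lower bound is due to Alon and Sudakov \cite{AS}, and the upper bound to Alon, Buci\'c and Sudakov \cite{ABS}. We answer the question, and determine $\log m_n(\log n)$ up to a factor $O(\log\log\log n)$.

\begin{theorem}\label{thm:main}
For all sufficiently large $n$,
\[
\frac{(\log\log n)^2}{130\log\log\log n}\le \log m_n(\log n)\le (5+o(1))(\log\log n)^2 .
\]
\end{theorem}

The upper bound is the case $k=\lceil\log n\rceil$ of the following result.

\begin{theorem}\label{thm:upper}
For all integers $n,k\ge2$,
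\[
m_n(k)\le \left(2^{14}k^2\lceil\log n\rceil^3\right)^{\lceil\log k\rceil}.
\]
\end{theorem}

The lower bound comes from a new Ramsey-type theorem.

\begin{theorem}\label{thm:lower}
Let $d\ge2$ and $q\ge\max\{10^4,12d^2\}$ be integers, and let $m=2^d$. Every graph with at least $\exp(q^{31})$ vertices has an induced subgraph on $m$ vertices whose independence number is less than $q^4$ or whose clique number is at most $m^{4\log\log q/\log q}$.
\end{theorem}

\begin{corollary}\label{cor:lower}
There is a constant $k_0$ such that, if $k_0\le k\le 2^{(\log n)^{1/70}}$ and $\ell=\min\{k,\log n\}$, then
\[
m_n(k)>k^{\log\ell/(130\log\log\ell)}.
\]
\end{corollary}

\begin{proof}
As $k\to\infty$ we have $\ell\to\infty$, and $\log k\le\ell^{1/70}$ for large $k$. Put
\[
q=\lfloor\ell^{1/32}\rfloor,\qquad d=\left\lceil\frac{\log k\,\log\ell}{130\log\log\ell}\right\rceil .
\]
For large $k$ we have $d\ge2$, $q\ge\max\{10^4,12d^2\}$, $q^{31}\le\ln n$ and $q^4\le k$. Moreover,
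\[
\frac{4d\log\log q}{\log q}\le\left(\frac{128}{130}+o(1)\right)\log k<\log k .
\]
Theorem~\ref{thm:lower} now gives $m_n(k)>2^d$.
\end{proof}

Taking $k=\log n$ gives the lower bound in Theorem~\ref{thm:main}. The corollary also shows that the Erd\H{o}s--O'Neil numbers behave very differently outside Tran's range. For each fixed integer $C\ge2$ and all large $k$, we get
\[
f_{2k-2}(k^C,k,k)\le\big\lceil 2^{(\log k)^{70}}\big\rceil,
\]
whereas extrapolating the formula for small $k$ would give $2^{\Theta(k^{C-1})}$.

\paragraph{Methods.}
For the upper bound, the vertices are binary words, and we put sparse random labels on pairs of prefixes of every length. This develops the idea of \cite{ABS} of combining lexicographic products with random perturbations. The last step, from almost complete pairs to cliques, follows Erd\H{o}s and Hajnal \cite{EH}.

For the lower bound, suppose that every $m$-set contains a large independent set. We show that any distribution on the vertices can be split into a \emph{random} pair of distributions which, on average, is sparse inside \emph{each} set fixed in advance (Lemma~\ref{lem:split}). Splitting $d$ times gives $2^d$ vertices with no large clique. The proof of the splitting lemma combines convex duality, an entropy increment, a form of dependent random choice (see \cite{FS}), and a leave-one-out argument of the kind used in learning theory (see \cite{BE}).

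The only outside tools are Chernoff's bound, Pinsker's inequality and the separating hyperplane theorem. We use Chernoff's bound in the following form: if $Z$ is binomial and $\E Z\le z$, then
\begin{equation}\label{eq:chernoff}
\PP(Z\ge4z)\le e^{-2z},\qquad \PP(Z<\E Z/2)\le e^{-\E Z/8}.
\end{equation}

\section{The construction}

In this section we prove Theorem~\ref{thm:upper}. Put
\[
L=\lceil\log n\rceil,\qquad p=\frac1{64kL},\qquad M=p^{-2},\qquad \Delta=4LM=2^{14}k^2L^3.
\]
We colour the pairs of $\{0,1\}^L$ red and blue so that every set of $\Delta^{\lceil\log k\rceil}$ vertices contains a $k$-clique of each colour. The red graph on any $n$ of the vertices then proves the theorem.

Write $x|i$ for the prefix of $x$ of length $i$. For each $i\in[L]$ and each unordered pair of distinct words of length $i$, independently choose a \emph{label}: red with probability $p$, blue with probability $p$, and blank otherwise. If $x|i\ne y|i$, the \emph{$i$th label} of the pair $xy$ is the label of $\{x|i,y|i\}$. The colour of $xy$ is its non-blank label of largest index. If it has no such label, colour it red.

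\begin{lemma}\label{lem:labels}
The labels can be chosen so that the following holds for every $i\in[L]$, every colour $c$, and every set $X$ of $M$ vertices with distinct prefixes of length $i$. Some pair in $X$ has $i$th label $c$, and at most a $1/(4k)$ fraction of such pairs fail to have colour $c$.
\end{lemma}

\begin{proof}
Fix $i,c,X$, and put $N=\binom M2$. The labels of index at least $i$ of the pairs in $X$ are mutually independent. Let $Z_1$ count the pairs in $X$ with $i$th label $c$. Let $Z_2$ count those among them which also have a non-blank label of larger index. Both variables are binomial, with $\E Z_1=pN$ and $\E Z_2\le2Lp^2N$. By \eqref{eq:chernoff}, we have $Z_1\ge pN/2$ and $Z_2\le8Lp^2N$ except with probability at most
\[
e^{-pN/8}+e^{-4Lp^2N}\le2e^{-2L(M-1)}.
\]
These two inequalities give $Z_1>0$ and $Z_2/Z_1\le16Lp=1/(4k)$. There are at most $2L\cdot2^{LM}$ choices of $(i,c,X)$, so a union bound completes the proof.
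\end{proof}

Fix such labels.

\begin{lemma}\label{lem:pair}
Let $c$ be a colour. Every set $S$ of at least $\Delta$ vertices contains disjoint sets $A,B$, each of size at least $2|S|/\Delta$, such that at most $|A||B|/(4k)$ pairs in $A\times B$ fail to have colour $c$.
\end{lemma}

\begin{proof}
Let $\tau=2|S|/\Delta=|S|/(2LM)\ge2$. For a word $a$, let $S_a$ be the set of elements of $S$ with prefix $a$. Call $a$ \emph{heavy} if $|S_a|\ge\tau$. The empty word is heavy and no word of length $L$ is heavy. Thus every element of $S$ has a non-heavy prefix which is a one-letter extension of a heavy word. It follows that there are at least $|S|/(2\tau)=LM$ heavy words. Hence there are $M$ heavy words of some common length $i\ge1$.

For each of these $M$ words $a$, choose $x_a\in S_a$ uniformly and independently. Let $\mathcal P$ be the set of pairs $\{a,b\}$ of these words with label $c$. By Lemma~\ref{lem:labels}, $\mathcal P$ is non-empty, and in every outcome $x_ax_b$ fails to have colour $c$ for at most $|\mathcal P|/(4k)$ of its members. So for some $\{a,b\}\in\mathcal P$ this failure has probability at most $1/(4k)$. Take $A=S_a$ and $B=S_b$.
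\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
Fix a colour $c$. We show by induction on $0\le j\le\lceil\log k\rceil$ that every set $S$ of at least $\Delta^j$ vertices contains a clique of colour $c$ and size $2^j$. The case $j=0$ is trivial.

For $j\ge1$, take $A,B$ from Lemma~\ref{lem:pair}. Both have size at least $2\Delta^{j-1}$. At least half of the vertices of $A$ send at most $|B|/(2k)$ edges of the other colour to $B$. By induction, these vertices contain a clique $Q$ of colour $c$ and size $2^{j-1}<k$. At least half of the vertices of $B$ are joined to all of $Q$ in colour $c$. By induction, they contain another clique of colour $c$ and size $2^{j-1}$. The union of the two cliques is as required.
\end{proof}

\section{The lower bound}\label{sec:lower}

For the rest of the paper, fix $d,q,m$ as in Theorem~\ref{thm:lower}, and a graph $G$ with vertex set $V$, where $|V|\ge\exp(q^{31})$. We may assume that
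\begin{equation}\label{eq:hyp}
\text{every set of $m$ vertices contains an independent set of size $q^4$.}
\end{equation}
Our task is to find $m$ vertices with small clique number.

Write $x\sim y$ for adjacency and $N(x)$ for the neighbourhood of $x$. No vertex is adjacent to itself. A \emph{distribution} is a probability measure on $V$ or on a subset of $V$. For non-negative measures $\alpha,\beta$ and a function $f$, write
\[
\|\alpha\|=\max_x\alpha(x),\qquad \alpha(f)=\sum_x\alpha(x)f(x),\qquad
\Gamma(\alpha,\beta)=\sum_{(x,y):\,x\sim y}\alpha(x)\beta(y).
\]
We write $f\alpha$ for the measure $x\mapsto f(x)\alpha(x)$, which is not normalized. Put $\delta=e^{-q/3}$.

\begin{lemma}[Splitting lemma]\label{lem:split}
For every distribution $\mu$ on $V$ there is a random pair $(\alpha,\beta)$ of distributions on $V$, taking finitely many values, such that
\begin{enumerate}
\item[(i)] $\|\alpha\|,\|\beta\|\le\exp(q^{30})\|\mu\|$ in every outcome;
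\item[(ii)] $\E[\alpha(x)+\beta(x)]\le6\mu(x)$ for every $x\in V$;
\item[(iii)] $\E\sqrt{\Gamma(\one_R\alpha,\one_R\beta)}\le(\mu(R)+\delta)/q$ for every $R\subseteq V$.
\end{enumerate}
\end{lemma}

We prove this in Section~\ref{sec:split}. Here we deduce Theorem~\ref{thm:lower} from it.

For a distribution $\mu$ and an integer $h\ge0$, define a random map $S(\mu,h):\{0,1\}^h\to V$ as follows. If $h=0$, its single value is a sample from $\mu$. If $h\ge1$, first sample the pair $(\alpha,\beta)$ given by Lemma~\ref{lem:split}. Then sample $S_0=S(\alpha,h-1)$ and $S_1=S(\beta,h-1)$, independently given $(\alpha,\beta)$. Finally set $S(0u)=S_0(u)$ and $S(1u)=S_1(u)$.

We measure a set $Q\subseteq\{0,1\}^h$ by its \emph{rank}, also known as its Horton--Strahler number. The empty set has rank $-1$. For $h=0$, the non-empty set has rank $0$. For $h\ge1$ and $Q\neq\emptyset$, put $Q_i=\{u:iu\in Q\}$ and
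\[
\rk Q=\max\big\{\rk Q_0,\ \rk Q_1,\ 1+\min\{\rk Q_0,\rk Q_1\}\big\}.
\]
If $\rk Q\le j$, where $j\ge0$, then $Q_0$ and $Q_1$ have rank at most $j$, and one of them has rank at most $j-1$. Induction and Pascal's identity give the standard bound (compare \cite{EHa})
\begin{equation}\label{eq:rank}
\rk Q\le j\quad\Longrightarrow\quad |Q|\le\sum_{i=0}^j\binom hi .
\end{equation}

Say that a map $S$ is \emph{$j$-rich in $R$} if there is a set $Q$ of rank at least $j$ such that $S(Q)\subseteq R$ and $S(u)\sim S(v)$ for all distinct $u,v\in Q$.

\begin{lemma}\label{lem:rich}
For every distribution $\mu$, every $R\subseteq V$, and all integers $0\le h\le d$ and $j\ge0$,
\[
\PP\big(S(\mu,h)\text{ is $j$-rich in }R\big)\le7^hq^{-j}\mu(R)+7^{dh}\delta .
\]
\end{lemma}

\begin{proof}
We use induction on $h$. For $h=0$, the probability is $\mu(R)$ if $j=0$, and is zero otherwise. Let $h\ge1$ and put $\varepsilon=7^{d(h-1)}\delta$.

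By induction and Lemma~\ref{lem:split}(ii), the probability that $S_0$ or $S_1$ is $j$-rich in $R$ is at most
\begin{equation}\label{eq:oneside}
6\cdot7^{h-1}q^{-j}\mu(R)+2\varepsilon .
\end{equation}
Suppose that $Q$ witnesses that $S$ is $j$-rich in $R$, but neither $S_0$ nor $S_1$ is $j$-rich in $R$. Then $j\ge1$, and both $Q_0$ and $Q_1$ have rank $j-1$. Consequently $S_0$ is $(j-1)$-rich in the set
\[
X=\{x\in R:\ S_1\text{ is $(j-1)$-rich in }R\cap N(x)\}.
\]

To bound the probability of this event, condition on $(\alpha,\beta)$. Put $c=7^{h-1}q^{-(j-1)}$ and $\gamma=\Gamma(\one_R\alpha,\one_R\beta)$. The induction hypothesis for $S_1$ gives
\[
\E[\alpha(X)\mid\alpha,\beta]\le\sum_{x\in R}\alpha(x)\big(c\,\beta(R\cap N(x))+\varepsilon\big)\le c\gamma+\varepsilon .
\]
The set $X$ is determined by $S_1$, so it is conditionally independent of $S_0$. The induction hypothesis for $S_0$ therefore gives
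\[
\PP(S_0\text{ is $(j-1)$-rich in }X\mid\alpha,\beta)
\le\min\{1,\ c^2\gamma+(c+1)\varepsilon\}\le c\sqrt\gamma+(c+1)\varepsilon .
\]
Average using Lemma~\ref{lem:split}(iii) and add \eqref{eq:oneside}. The total is at most
\[
7^hq^{-j}\mu(R)+c\delta+(c+3)\varepsilon .
\]
Since $\delta\le\varepsilon$ and $c\le7^{d-1}$, the last two terms sum to at most $(2c+3)\varepsilon\le7^d\varepsilon$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Let $\mu$ be uniform on $V$, let $S=S(\mu,d)$, and put $t=4d/\log q\le d$. By Lemma~\ref{lem:rich} and $q\ge12d^2$, the probability that $S$ is $(\lfloor t\rfloor+1)$-rich in $V$ is at most
\[
(7/16)^d+(7/e^4)^{d^2}<1/2 .
\]
Conditional on all the distributions chosen in the recursion, the values of $S$ are independent. By Lemma~\ref{lem:split}(i), their distributions have all point masses at most $\exp(dq^{30})/|V|$. So $S$ fails to be injective with probability at most $4^d\exp(dq^{30}-q^{31})<1/2$.

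Choose an injective $S$ which is not $(\lfloor t\rfloor+1)$-rich in $V$. Its image has $m$ vertices. By \eqref{eq:rank}, every clique in the image has size at most
\[
\sum_{i\le t}\binom di\le\left(\frac{ed}t\right)^t\le(\log q)^t=m^{4\log\log q/\log q}.\qedhere
\]
\end{proof}

\section{Proof of the splitting lemma}\label{sec:split}

By duality, it will be enough to find one pair of distributions that works on average against a given random set $R$. We treat random functions in place of random sets. A \emph{random weight} on a non-empty set $U\subseteq V$ is a random function $g:U\to[e^{-q},e^q]$, taking finitely many values, such that $\E g(x)=1$ for every $x\in U$.

\subsection{Regularizing a random weight}

We first pass to a subset on which all well-spread distributions give $g$ nearly the same average. This step does not involve the graph.

\begin{lemma}\label{lem:reg}
Let $g$ be a random weight on $U$. There are a distribution $\lambda$ on $U$ and a set $W\subseteq U$, with $|W|\ge\exp(-2q^{29})|U|$, such that every distribution $\alpha$ on $W$ with $\|\alpha\|\le\exp(q^{21})/|W|$ satisfies
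\[
\E|\alpha(g)-\lambda(g)|\le q^{-3}.
\]
\end{lemma}

\begin{proof}
For a distribution $\alpha$ on $U$, put $\Psi(\alpha)=\E[\alpha(g)\ln\alpha(g)]$. Since $\E\alpha(g)=1$ and $\alpha(g)\le e^q$, we have $0\le\Psi(\alpha)\le q$. By compactness, there is a distribution $\lambda$ on $U$ maximizing
\[
\Psi(\lambda)-q^{-28}\ln\|\lambda\|.
\]
Comparison with the uniform distribution gives $\|\lambda\|\le\exp(q^{29})/|U|$.

Put $u(x)=\E[g(x)\ln\lambda(g)]$. Then $u\le q$ and $\lambda(u)=\Psi(\lambda)$. Let
\[
W=\{x\in U:u(x)\ge\Psi(\lambda)-q^{-7}\}.
\]
The function $u-\Psi(\lambda)+q^{-7}$ has $\lambda$-average $q^{-7}$, is at most $2q$, and is negative outside $W$. Hence $\lambda(W)\ge q^{-9}$, and so $|W|\ge q^{-9}/\|\lambda\|\ge\exp(-2q^{29})|U|$.

Let $\alpha$ be as in the statement. Then $\|\alpha\|\le q^9\exp(q^{21})\|\lambda\|\le\exp(2q^{21})\|\lambda\|$, so maximality gives $\Psi(\alpha)\le\Psi(\lambda)+2q^{-7}$. As $\alpha$ is supported on $W$,
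\[
\E\left[\alpha(g)\ln\frac{\alpha(g)}{\lambda(g)}\right]=\Psi(\alpha)-\alpha(u)\le3q^{-7}.
\]
Both $\alpha(g)$ and $\lambda(g)$ are probability densities on the space on which $g$ is defined, and the left side is their relative entropy. Pinsker's inequality gives $\E|\alpha(g)-\lambda(g)|\le\sqrt{6q^{-7}}\le q^{-3}$.
\end{proof}

\subsection{A pair that stays sparse after reweighting}

The next lemma is the only place where \eqref{eq:hyp} is used. We draw many independent copies of the weight, and sample vertices that are each biased by a few of the copies. We then condition on some non-adjacencies, chosen so that the first two vertices become unlikely to be adjacent. By symmetry, this remains true when those two vertices alone are biased by the last copy. That copy then serves as a fresh weight.

\begin{lemma}\label{lem:core}
Let $g$ be a random weight on $U$. There are fixed distributions $\alpha_1,\alpha_2$ on $U$, with $\|\alpha_1\|,\|\alpha_2\|\le\exp(3q^{29})/|U|$, such that
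\[
\E\sqrt{\Gamma(g\alpha_1,g\alpha_2)}\le\frac1{3q}.
\]
\end{lemma}

\begin{proof}
Take $\lambda$ and $W$ from Lemma~\ref{lem:reg}. Call a distribution $\alpha$ on $W$ \emph{admissible} if $\|\alpha\|\le\exp(q^{21})/|W|$. Admissible distributions satisfy the required bound on point masses.

Since $\E\lambda(g)=1$, we can define the law of a random function $f$ by
\[
\E\varphi(f)=\E\big[\lambda(g)\,\varphi(g/\lambda(g))\big]\quad\text{for all }\varphi.
\]
Then $\max f/\min f\le e^{2q}$ in every outcome, and
\begin{equation}\label{eq:adm}
\E|\alpha(f)-1|\le q^{-3}\quad\text{for every admissible }\alpha.
\end{equation}
By homogeneity, $\E\sqrt{\Gamma(f\alpha_1,f\alpha_2)}=\E\sqrt{\Gamma(g\alpha_1,g\alpha_2)}$. It suffices to find admissible $\alpha_1,\alpha_2$ for which this is at most $1/(3q)$.

\medskip\noindent\emph{Step 1: the experiment.}
Set
\[
r=q^4,\qquad\theta=q^{-7},\qquad s=q^{19},\qquad\text{so that}\quad r\theta=q^{-3}\quad\text{and}\quad\theta^2s=qr.
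\]
Every sequence of $mr$ vertices has $r$ pairwise non-adjacent terms. Indeed, either some vertex occurs $r$ times, or there are $m$ distinct vertices and \eqref{eq:hyp} applies. Therefore $r$ independent samples from \emph{any} one distribution on $V$ are pairwise non-adjacent with probability at least
\begin{equation}\label{eq:many}
\binom{mr}r^{-1}\ge(em)^{-r}\ge e^{-qr}.
\end{equation}

Let $F=(f_1,\dots,f_s)$ consist of independent copies of $f$. For $I\subseteq[s]$, let $\nu_I$ be the distribution on $W$ proportional to $\prod_{i\in I}f_i$. Then
\begin{equation}\label{eq:nu}
\|\nu_I\|\le e^{2qs}/|W|=\exp(2q^{20})/|W|,
\end{equation}
so $\nu_I$ is admissible. For fixed $F$, let $P_F$ denote probability in the following experiment. Independently for each $a\in[r]$, choose $I_a\subseteq[s]$ by including each index independently with probability $\theta$, and then sample $x_a$ from $\nu_{I_a}$. Under $P_F$, the vertices $x_1,\dots,x_r$ are independent and identically distributed.

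List the pairs of $[r]$ in a fixed order. Let $E_i$ be the event that $x_a\not\sim x_b$ for each of the first $i$ pairs $\{a,b\}$. By \eqref{eq:many} and the inequality $1-y\le-\ln y$, for every $F$ we have
\[
\sum_{i=1}^{\binom r2}\big(1-P_F(E_i\mid E_{i-1})\big)\le-\ln P_F\big(E_{\binom r2}\big)\le qr.
\]
Average over $F$, and choose the index $i$ whose term has the smallest expectation. Relabel $[r]$ so that the $i$th pair is $\{1,2\}$. Let $H$ be the set of the preceding pairs, let $E=E_{i-1}$, and let $D$ be the event $x_1\sim x_2$. Note that $H$ does not depend on $F$, and that $\{1,2\}\notin H$. We have
\begin{equation}\label{eq:ED}
P_F(E)\ge e^{-qr}\ \text{ for all }F,\qquad \E_F P_F(D\mid E)\le\frac{2q}{r-1}\le3q^{-3}.
\end{equation}

\medskip\noindent\emph{Step 2: the last weight.}
Let $A$ be the event that the index $s$ belongs to none of $I_1,\dots,I_r$. Let $B$ be the event that it belongs to $I_1$ and $I_2$ and to no other $I_a$.

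Suppose that $Z\le s$ is binomial under $P_F$, with mean at most $z$, where $z\ge qr$. By \eqref{eq:chernoff} and \eqref{eq:ED}, $P_F(Z\ge4z\mid E)\le e^{-qr}\le1/s$. So for any event $C$, the conditional expectation of $Z\one_C$ given $E$ is at most $4zP_F(C\mid E)+1$. Apply this first with $Z=|I_1\cup\dots\cup I_r|$, $z=r\theta s$ and $C$ the whole space. Then apply it with $Z=|I_1\cap I_2|$, $z=\theta^2s$ and $C=D$. We get
\begin{align*}
\sum_{j=1}^sP_F(j\in I_1\cup\dots\cup I_r\mid E)&\le4r\theta s+1,\\
\sum_{j=1}^sP_F(\{j\in I_1\cap I_2\}\cap D\mid E)&\le4\theta^2sP_F(D\mid E)+1.
\end{align*}
The law of $F$ is invariant under permutations of $[s]$, and $D$ and $E$ depend only on the vertices $x_a$. Thus, in each sum, all $s$ terms have the same expectation over $F$. Using \eqref{eq:ED} and $1/s=\theta^2q^{-5}$, we obtain
\begin{equation}\label{eq:AB}
\E_FP_F(A^c\mid E)\le5q^{-3},\qquad \E_FP_F(B\cap D\mid E)\le13\theta^2q^{-3}.
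\end{equation}

Call $F$ \emph{good} if $P_F(A\mid E)\ge1/2$, and define
\[
\rho(F)=\frac{P_F(E\cap D\mid B)}{P_F(E\mid A)}
=\frac{(1-\theta)^2}{\theta^2}\cdot\frac{P_F(B\cap D\mid E)}{P_F(A\mid E)}.
\]
Here $P_F(E\mid A)\ge e^{-qr}$ by \eqref{eq:many}, because the $x_a$ remain independent and identically distributed given $A$. From \eqref{eq:AB},
\begin{equation}\label{eq:rho}
\PP(F\text{ is not good})\le10q^{-3},\qquad\E[\rho(F)\one_{\{F\text{ good}\}}]\le26q^{-3}.
\end{equation}

\medskip\noindent\emph{Step 3: a pair that is independent of the last weight.}
Put $F'=(f_1,\dots,f_{s-1})$, $J_a=I_a\setminus\{s\}$, and
\[
\xi=(J_1,\dots,J_r,x_3,\dots,x_r).
\]
The law of $\xi$ is the same under $P_F(\,\cdot\mid A)$ and under $P_F(\,\cdot\mid B)$, and it depends only on $F'$. Call this law $\pi$.

For $a\in\{1,2\}$, let $W_a$ be the set of $x\in W$ such that $x\not\sim x_b$ whenever $\{a,b\}\in H$. Since $\{1,2\}\notin H$, both sets are determined by $\xi$. Put
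\[
w(\xi)=\nu_{J_1}(W_1)\,\nu_{J_2}(W_2)\prod_{\{a,b\}\in H,\ a,b\ge3}\one_{\{x_a\not\sim x_b\}}.
\]
When $w(\xi)>0$, let $\alpha_a$ be $\nu_{J_a}$ conditioned on $W_a$, and put
\[
T=\Gamma(f_s\alpha_1,f_s\alpha_2),\qquad Y=\frac{T}{\nu_{J_1}(f_s)\,\nu_{J_2}(f_s)}.
\]
Note that $w(\xi)$, $\alpha_1$ and $\alpha_2$ are determined by $(F',\xi)$.

Given $\xi$ and $A$, the vertices $x_1,x_2$ are independent, with laws $\nu_{J_a}$. Given $\xi$ and $B$, they are independent, with laws $f_s\nu_{J_a}/\nu_{J_a}(f_s)$. Hence
\begin{equation}\label{eq:identity}
P_F(E\mid A)=\sum_\xi\pi(\xi)w(\xi),\qquad P_F(E\cap D\mid B)=\sum_{\xi:\,w(\xi)>0}\pi(\xi)w(\xi)Y.
\end{equation}

From now on we work in the following probability space: sample $F$, and then sample $\xi$ with probability proportional to $\pi(\xi)w(\xi)$. The latter law depends only on $F'$. Therefore \emph{$f_s$ is independent of $(F',\xi)$}. Also, \eqref{eq:identity} says that $\E[Y\mid F]=\rho(F)$.

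Let $K$ be the event that $w(\xi)\ge q^{-3}e^{-qr}$. It is determined by $(F',\xi)$. Since $\sum_\xi\pi(\xi)w(\xi)\ge e^{-qr}$, we have $\PP(K)\ge1-q^{-3}\ge1/2$. On $K$, both $\alpha_1$ and $\alpha_2$ are admissible, because \eqref{eq:nu} gives
\[
\|\alpha_a\|\le\frac{\|\nu_{J_a}\|}{w(\xi)}\le\frac{q^3\exp(q^5+2q^{20})}{|W|}\le\frac{\exp(q^{21})}{|W|}.
\]

\medskip\noindent\emph{Step 4: the estimate.}
By independence and \eqref{eq:adm}, $\PP(\nu_{J_a}(f_s)>2)\le q^{-3}$ for $a=1,2$. Outside these two events, $T\le4Y$. Thus \eqref{eq:rho} gives
\[
\E\min\{1,T\}\le(2+10+4\cdot26)q^{-3}=116q^{-3}.
\]
We always have $T\le\alpha_1(f_s)\alpha_2(f_s)$. Using the arithmetic--geometric mean inequality when $T>1$, we get
\[
\sqrt T\le\sqrt{\min\{1,T\}}+\tfrac12|\alpha_1(f_s)-1|+\tfrac12|\alpha_2(f_s)-1|.
\]
Apply the Cauchy--Schwarz inequality to the first term, and independence and \eqref{eq:adm} to the other two. This gives
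\[
\E[\one_K\sqrt T]\le\sqrt{116}\,q^{-3/2}+q^{-3}\le12q^{-3/2}.
\]
As $\PP(K)\ge1/2$ and $q\ge10^4$, some outcome of $(F',\xi)$ in $K$ satisfies
\[
\E[\sqrt T\mid F',\xi]\le24q^{-3/2}\le\frac1{3q}.
\]
Conditional on this outcome, $f_s$ still has the law of $f$. The corresponding $\alpha_1,\alpha_2$ are as required.
\end{proof}

\subsection{Duality}

\begin{proof}[Proof of Lemma~\ref{lem:split}]
Let $\mathcal K$ be the set of pairs of distributions satisfying (i). It is compact and contains $(\mu,\mu)$. To each $(\alpha,\beta)\in\mathcal K$ associate the vector with coordinates
\[
\alpha(x)+\beta(x)-6\mu(x)\quad(x\in V),\qquad
\sqrt{\Gamma(\one_R\alpha,\one_R\beta)}-\frac{\mu(R)+\delta}q\quad(R\subseteq V).
\]
We must show that the convex hull of these vectors contains a vector with no positive coordinate. Suppose not. The convex hull is compact, so it can be strictly separated from the non-positive orthant. Thus there are non-negative numbers $a(x)$ and $b_R$ such that every $(\alpha,\beta)\in\mathcal K$ satisfies
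\begin{equation}\label{eq:sep}
\alpha(a)+\beta(a)+\sum_Rb_R\sqrt{\Gamma(\one_R\alpha,\one_R\beta)}>6\mu(a)+\frac bq,
\quad\text{where } b=\sum_Rb_R(\mu(R)+\delta).
\end{equation}
By compactness, we may increase these numbers slightly and assume that they are all positive.

Choose a random set $R$ with probability $b_R(\mu(R)+\delta)/b$, and define
\[
h(x)=\frac{\one_R(x)+\delta}{\mu(R)+\delta},\qquad \bar h(x)=\E h(x).
\]
Then $\delta/2\le h\le2/\delta$ and $\mu(\bar h)=1$. By Markov's inequality, the set
\[
U=\{x\in V:\ a(x)\le3\mu(a),\ \bar h(x)\le3\}
\]
has $\mu(U)\ge1/3$. Hence $|U|\ge1/(3\|\mu\|)$.

Since $4/\delta^2\le e^q$, the function $g=h/\bar h$ is a random weight on $U$. Let $\alpha,\beta$ be the two distributions on $U$ given by Lemma~\ref{lem:core}. Their point masses are at most $3\exp(3q^{29})\|\mu\|\le\exp(q^{30})\|\mu\|$, so $(\alpha,\beta)\in\mathcal K$. By the definition of $U$, we have $\alpha(a)+\beta(a)\le6\mu(a)$. Finally, $h\le3g$ on $U$, so
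\[
\sum_Rb_R\sqrt{\Gamma(\one_R\alpha,\one_R\beta)}
\le b\,\E\sqrt{\Gamma(h\alpha,h\beta)}\le3b\,\E\sqrt{\Gamma(g\alpha,g\beta)}\le\frac bq .
\]
This contradicts \eqref{eq:sep}.
\end{proof}

This completes the proofs of Theorems~\ref{thm:lower} and~\ref{thm:main}.

\section{The remaining gap}

We do not know whether the factor $\log\log\log n$ in Theorem~\ref{thm:main} can be removed. It enters only through \eqref{eq:rank}. The proof finds $2^d$ vertices in which every clique has rank $t=O(d/\log\log n)$, but an unbalanced set of rank $t$ can have about $(d/t)^t$ elements, rather than $2^t$. It remains open whether $\log m_n(\log n)=\Theta((\log\log n)^2)$.

\end{document}
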